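\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}

\title{A pointwise closing lemma for polynomial automorphisms of $\mathbb{C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cd}{{\cc^2}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\Omega}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\inv}{^{-1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\begin{document}

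\begin{abstract}
For a dissipative polynomial diffeomorphism of $\cd$, we show that every orbit in the forward Julia set stays close to $J^*$, the closure of the saddle periodic points, during infinitely many time intervals $[n,\kappa n]$, where $\kappa>1$. This extends Dujardin's ergodic closing lemma from invariant measures to individual orbits. We also answer his question on $\omega$-limit sets in the negative: for every dissipative Jacobian, there is a Hénon map with a recurrent point in $J\setminus J^*$.
\end{abstract}

\maketitle

\section{Introduction and results}

Consider a polynomial diffeomorphism $f$ of $\cd$ with positive entropy, which is dissipative: $\abs{\jac(f)}<1$. Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbit, and put $K=K^+\cap K^-$, $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The closure $J^*$ of the saddle periodic points is a subset of $J$. The two sets are known to coincide under various hyperbolicity assumptions \cite{bs1, saddle, gp, lp}.

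Without such assumptions, one may ask for a closing lemma: how much recurrence forces a point of $J$ to belong to $J^*$? Katok's theorem \cite{katok} applies to the typical points of hyperbolic measures. Dujardin \cite{closing}, motivated by the work of Crovisier and Pujals \cite{cp}, proved that \emph{every invariant probability measure on $J$ is supported in $J^*$}. He deduced that $\omega(x)$ meets $J^*$ for all $x\in J^+$, and asked whether $\omega(x)\subset J^*$. A positive answer would place all the recurrent points of $J$ in $J^*$.

\medskip

Our first result strengthens Dujardin's theorem to a statement in which there is no measure and no exceptional orbit.

\begin{thm}\label{thm:main}
Let $f$ be a dissipative polynomial diffeomorphism of $\cd$ with positive entropy. There exists $\kappa>1$, depending only on $f$, with the following property. For every $x\in J^+$ and every neighborhood $U$ of $J^*$, there are infinitely many $n$ such that
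$$f^i(x)\in U\quad\text{for all } n\leq i\leq\kappa n.$$
\end{thm}

\begin{cor}\label{cor:main}
Let $x\in J^+$ and let $(n_j)$ be an increasing sequence with $\limsup n_{j+1}/n_j<\kappa$. Then $(f^{n_j}(x))$ has a cluster point in $J^*$. In particular, if $x$ returns to each of its neighborhoods along such a sequence, then $x\in J^*$.
\end{cor}

Indeed, $[n,\kappa n]$ contains some $n_j$ when $n$ is large. To recover the theorem of \cite{closing}, suppose that an invariant probability measure charges a compact subset of $J\setminus J^*$. By Birkhoff's theorem some orbit visits this set with a positive limiting frequency. The times of these visits satisfy $n_{j+1}/n_j\to1$, contrary to the corollary. Invariant measures give no information on sequences of density zero, such as the squares, the primes or $\lfloor e^{\sqrt j}\rfloor$, whereas the corollary covers them all.

\medskip

It is natural to try to remove the condition on $(n_j)$, and this amounts to Dujardin's question. Our second result shows that it cannot be done, however strong the dissipation.

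\begin{thm}\label{thm:example}
For every $b\in\cc$ with $0<\abs b<1$, there exist a Hénon map $f(x,y)=(p(x)-by,x)$, an open ball $B\subset\cd$ and a point $z\in J\cap B$ such that
$$J^*\cap B=\emptyset\qquad\text{and}\qquad J\cap B=J^-\cap B\subset\omega(z).$$
In particular $z$ is a recurrent point of $J\setminus J^*$, and $\omega(z)\not\subset J^*$.
\end{thm}

Thus for these maps $J\setminus J^*$ is non-empty, and a single orbit is dense in a relatively open part of it. By Corollary \ref{cor:main}, $B$ contains no periodic point of any type, and the returns of $z$ to compact subsets of $B$ have gaps of geometric size. The degree of $p$ is large. We do not know the best value of $\kappa$, and we do not treat the conservative case.

\medskip

\noindent{\bf Sources of the methods.} From \cite{closing} we take the idea of sliding an orbit along a stable curve onto the unstable manifold of a saddle, where Lemma \ref{lem:known} below applies. Here this is done in finite time and repeatedly, which replaces the use of Pesin theory, hedgehogs and the classification of recurrent Fatou components. Theorem \ref{thm:example} relies on infinite chains of tangencies, adjusted by means of finitely many parameters. This scheme is due to Berger and Biebler \cite{bb}, who used it to construct wandering Fatou components, following \cite{cv, ks}. Lemma \ref{lem:gap} is a gap lemma in the style of Buzzard \cite{buzzard} and Biebler \cite{biebler}. The principle that rescaled passages near tangencies can imitate arbitrary maps comes from the work of Gonchenko, Shilnikov and Turaev (see \cite{turaev}). We prove the versions that we need.

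\section{Proofs}

Theorem \ref{thm:main} is proved in \S\ref{ss:prelim}--\ref{ss:nonlac}, and Theorem \ref{thm:example} in \S\ref{ss:family}--\ref{ss:return}. The two parts are independent.

\subsection{Preliminaries}\label{ss:prelim}

By \cite{fm} we may assume that $f$ is a composition of Hénon maps, of degree $d\geq2$. Put $\delta=\abs{\jac(f)}$. We use the following standard facts \cite{fm, bs1, bs2, bls}. The Green functions $G^\pm\geq0$ are continuous, vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. The function $\max(G^+,G^-)$ is proper, and $\set{G^+\leq1}$ accumulates at a single point of the line at infinity. Since $\delta<1$ we have $K^-=J^-$, and the unstable manifold of any saddle is dense in this set.

Fix a saddle periodic point, and let $W^u\simeq\cc$ be its unstable manifold.

\begin{lem}[{\cite[Lemma 5.1]{dl}, \cite[Lemmas 2.1 and 2.2]{closing}}]\label{lem:known}
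\begin{enumerate}[(i)]
\item The boundary of $W^u\cap K^+$, for the intrinsic topology of $W^u$, is contained in $J^*$.
\item Every non-constant entire curve in $K^+$ has a transverse intersection with $W^u$.
\end{enumerate}
\end{lem}

Since $W^u$ accumulates on itself in the $C^1$ topology, the intersection in (ii) can be taken at a non-critical parameter of the entire curve.

Let $\cN$ be the closed $2$-neighborhood of $K$, and let $g_0$ be the maximum of $G^++G^-$ on the closed $1$-neighborhood of $\cN$. Fix a ball $\cN'$ containing the $1$-neighborhood of $\set{\max(G^+,G^-)\leq3g_0}$, and a bound $L\geq2$ for the first and second derivatives of $f^{\pm1}$ on $\cN'$. Until the end of \S\ref{ss:nonlac}, the constants $C$, $C_0$, $C_1$ depend only on $f$.

By a \emph{free disk} we mean a holomorphic map $\phi:\dd\to W^u$ whose image avoids $J^*$.

\begin{lem}\label{lem:harnack}
If $\phi$ is a free disk and $\dist(f^m\phi(0),\cN)\leq1$, then for $0\leq i\leq m$ the first two derivatives of $f^i\circ\phi$ are bounded by $C$ on $\set{\abs\zeta\leq1/4}$.
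\end{lem}

\begin{proof}
By Lemma \ref{lem:known}(i), $G^+\circ\phi$ is either zero or positive and harmonic. By Harnack's inequality, $G^+(f^i\phi(\zeta))\leq3g_0$ for $\abs\zeta\leq1/2$. Hence $f^i\phi(\zeta)\in\cN'$, and we apply the Cauchy estimates.
\end{proof}

\begin{lem}\label{lem:zalcman}
There exists $C_0$ such that the following holds. Let $\psi:\dd\to\cd$ be holomorphic, with $\psi(0)\in\cN$, $\abs{\psi'(0)}\geq C_0$ and $G^+\circ\psi\leq1/C_0$. Then there are $\zeta_0\in\dd$ and a holomorphic map $\phi_0:\dd\to W^u$ such that
$$\phi_0(0)=\psi(\zeta_0),\qquad \sup\abs{\phi_0'}\leq1,\qquad \abs{\det(\phi_0'(0),\psi'(\zeta_0))}\geq1.$$
\end{lem}

\begin{proof}
Otherwise, let $\psi_n$ be a counterexample for $C_0=n$. By Zalcman's lemma, along a subsequence $\psi_n(a_n+\rho_n\zeta)$ converges to a non-constant entire curve in $\mathbb P^2$, with $\rho_n\to0$. This curve meets the line at infinity in at most one point, so by Hurwitz's theorem it lies in $\cd$, and hence in $K^+$. Its transverse intersection with $W^u$ persists for large $n$. Since $\rho_n\to0$, the conclusion then holds for $\psi_n$, a contradiction.
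\end{proof}

\begin{lem}\label{lem:perturb}
Let $g=f^{\pm1}$ and let $y_0,\ldots,y_l$ be a $g$-orbit in $\cN$. Assume that $\norm{Dg^{j-i}(y_i)}\leq M\mu^{j-i}$ for $i\leq j$, where $\mu\geq1$ and $M\geq4Ll$. If $\abs{z-y_0}\leq M^{-3}\mu^{-l}$, then $\abs{g^i(z)-y_i}\leq2M\mu^i\abs{z-y_0}$ for $0\leq i\leq l$.
\end{lem}

\begin{proof}
Put $u_i=\mu^{-i}\abs{g^i(z)-y_i}$. Summing the Taylor remainders gives $u_j\leq Mu_0+LM\mu^l\sum_{i<j}u_i^2$. By induction, $u_j\leq Mu_0(1+4LlM^2\mu^lu_0)\leq2Mu_0$.
\end{proof}

\subsection{The non-lacunary case}\label{ss:nonlac}

We first attach a free disk to every orbit segment which is not too close to $J^*$ and along which the derivative grows regularly.

\begin{lem}\label{lem:disk}
Let $0<\eta\leq\abs{\log\delta}/20$, let $l$ be large in terms of $\eta$, and put $M=e^{\eta l}$. Let $y_0,\ldots,y_l$ be an orbit in $\cN$ such that, for some $\mu\geq1$ and all $i\leq j$,
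$$\dist(y_i,J^*)\geq M\inv,\qquad\norm{Df^{j-i}(y_i)}\leq M\mu^{j-i},\qquad\Vert Df^l(y_0)\Vert\geq M\inv\mu^l.$$
Then there is a free disk $\phi$ such that
$$\abs{f^i\phi(0)-y_i}\leq M^4\delta^i\ \text{ for } l/2\leq i\leq l,\qquad\text{and}\qquad\vert(f^l\phi)'(0)\vert\geq M^{-C_1}\mu^l.$$
Moreover $\log\mu\leq(C_1+1)\eta$.
\end{lem}

\begin{proof}
Put $\Lambda=\mu/\delta$. For a $2\times2$ matrix, $\norm{A\inv}=\norm A/\abs{\det A}$. Thus $\norm{Df^{i-j}(y_j)}\leq M\Lambda^{j-i}$, and there is a vector $v$ with $\vert Df^{-l}(y_l)v\vert=M$ and $\abs v\leq M^2\Lambda^{-l}\leq1$. The disk $\psi(\zeta)=f^{-l}(y_l+\zeta v)$ satisfies $\abs{\psi'(0)}=M$ and $G^+\circ\psi\leq g_0d^{-l}$. Let $\zeta_0$ and $\phi_0$ be given by Lemma \ref{lem:zalcman}, and put $z_i=f^i\phi_0(0)$.

Let $i_0$ be the least integer with $\delta^{i_0}\leq M^{-5}$; then $i_0\leq l/2$. Since $\abs{z_l-y_l}\leq M^{-3}\Lambda^{i_0-l}$, Lemma \ref{lem:perturb} for $f\inv$ gives
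$$\abs{z_i-y_i}\leq2M^3\Lambda^{-i}\leq2M^3\delta^i\qquad(i_0\leq i\leq l).$$
Set $\phi(\zeta)=\phi_0(\varrho\zeta)$ with $\varrho=M^{-2}L^{-i_0}$. The unit balls about $z_0,\ldots,z_l$ lie in $\cN'$, because $G^+(z_i)\leq g_0$ and $G^-(z_i)=0$. Therefore $f^{i_0}\phi(\dd)\subset B(y_{i_0},3M^{-2})$. This ball avoids $J^*$, so $\phi$ is free. The Jacobian being constant,
$$\varrho\,\delta^l\leq\vert\det((f^l\phi)'(0),v)\vert\leq M^2\Lambda^{-l}\vert(f^l\phi)'(0)\vert.$$
As $\varrho\geq M^{-C}$, this is the required lower bound. Comparing it with Lemma \ref{lem:harnack} gives the last assertion.
\end{proof}

The last assertion remains true without the regularity assumption, in the following form.

\begin{lem}\label{lem:slow}
For every $\eta>0$ there exists $\eta'\in(0,\eta]$ such that the following holds for large $l$. If $y_0,\ldots,y_h$ is an orbit in $\cN$, with $h\leq l$ and $\dist(y_i,J^*)\geq e^{-\eta'l}$ for all $i$, then $\Vert Df^h(y_0)\Vert\leq e^{\eta l}$.
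\end{lem}

\begin{proof}
Choose $\tau\in(0,1)$ so small that $\eta_1=\tau\log L$ is less than both $\abs{\log\delta}/20$ and $\eta/(C_1+1)$. For $I=[i,j]\subset[0,h]$, of length $\abs I=j-i\geq1$, put $a(I)=\log\norm{Df^{j-i}(y_i)}$. Suppose that $a([0,h])>\eta l$. Choose $I$ maximizing $a(I)/\abs I^{1-\tau}$, and put $\log\mu=a(I)/\abs I$. Then
$$\log L\geq\log\mu\geq\eta\,(l/\abs I)^\tau\geq\eta,$$
so $\abs I\geq cl$ with $c=(\eta/\log L)^{1/\tau}$. Since $u^{1-\tau}\leq u+\tau$ for $u\geq0$, every $I'\subset I$ satisfies
$$a(I')\leq a(I)\left(\abs{I'}/\abs I\right)^{1-\tau}\leq\abs{I'}\log\mu+\eta_1\abs I.$$
If $\eta'\leq c\eta_1$, Lemma \ref{lem:disk} applies to the segment $I$ with the constant $\eta_1$. It gives $\log\mu\leq(C_1+1)\eta_1<\eta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\eta>0$ be a small constant depending only on $f$, to be specified below. Let $\eta'$ be given by Lemma \ref{lem:slow}, put $c=2\eta/\abs{\log\delta}$, and choose $\kappa>1$ with $(\kappa-1)(1+1/c)\log L<\eta'$.

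Let $x\in K^+$ and $x_n=f^n(x)$. Assume that the conclusion of the theorem fails for $x$; we must show that $x\in\Int K^+$. There are $\e\in(0,1)$ and $N$ such that for each $n\geq N$, the interval $[n,\kappa n]$ contains a \emph{remote time}, that is, an integer $i$ with $\dist(x_i,J^*)\geq2\e$. We will enlarge $N$ a finite number of times. In particular we assume that $\dist(x_n,K)\leq1$ for $n\geq N$.

Fix a remote time $m>N$; the choice of $N$ will not depend on it. For $N\leq n\leq m$ put
$$r_n=e^{-\eta n/2},\qquad d_n(y,y')=\max_{0\leq i\leq m-n}\abs{f^i(y)-f^i(y')}.$$
We prove by downward induction on $n$ that
\begin{equation}\tag{$*_n$}
d_n(y,x_n)\leq\e-\sqrt{r_n}\ \text{ and }\ \abs{y-y'}\leq r_n\quad\Longrightarrow\quad d_n(y,y')\leq\sqrt{r_n}.
\end{equation}
This is enough: taking $y=x_N$ in $(*_N)$ and letting $m\to\infty$, we get $B(x_N,r_N)\subset K^+$.

Put $l=\lfloor cn\rfloor$, $M=e^{\eta l}$ and $n'=n+l$. Then $r_n$ is comparable to $\delta^{l/4}$, and $r_{n'}=M^{-1/2}r_n$. Call a quantity \emph{negligible} if its norm is at most $M^C\delta^{l/2}$. Finitely many exponents $C$ occur below, none of which depends on $\eta$, and we choose $\eta$ so that $M^C\leq\delta^{-l/20}$ for all of them. For large $N$, negligible quantities are then smaller than $r_{n'}/2$, and
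$$M^Cr_n\leq\sqrt{r_{n'}}\leq\tfrac13\sqrt{r_n}.$$

Let $y$, $y'$ be as in $(*_n)$ and put $y_i=f^i(y)$. These points lie in $\cN$ for $i\leq m-n$. Let $i\leq\min(l,m-n)$. The first remote time from $n+i$ on is at most $\min(m,\kappa(n+i))$, and at that time the orbit of $y$ is at distance at least $\e$ from $J^*$. Hence
$$\dist(y_i,J^*)\geq\e L^{-(\kappa-1)(n+l)}\geq e^{-\eta'l}.$$
By Lemma \ref{lem:slow}, $\norm{Df^{j-i}(y_i)}\leq M$ for $i\leq j\leq\min(l,m-n)$. In this range Lemma \ref{lem:perturb} gives $\abs{f^i(y')-y_i}\leq2Mr_n\leq\sqrt{r_n}$. This proves $(*_n)$ when $n'\geq m$.

Assume now that $n'<m$. It remains to bound $d_{n'}(y_l,f^l(y'))$. By Lemma \ref{lem:perturb} and the Cauchy estimates, the second derivative of $f^{j-i}$ is at most $M^7$ on $B(y_i,M^{-4})$. Thus, up to a negligible error,
$$f^l(y')=y_l+v,\qquad\text{where } v=Df^l(y)(y'-y).$$
If $\Vert Df^l(y)\Vert\leq M\inv$, then $\vert f^l(y')-y_l\vert\leq r_{n'}$, and we conclude by $(*_{n'})$.

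Otherwise, let $\phi$ be the free disk given by Lemma \ref{lem:disk} with $\mu=1$, and put $z=f^l\phi(0)$. Since $z-y_l$ is negligible, $(*_{n'})$ yields
\begin{equation}\label{eq:first}
d_{n'}(y_l,z)\leq\sqrt{r_{n'}}.
\end{equation}
In particular $f^{m-n}\phi(0)\in\cN$, so Lemma \ref{lem:harnack} controls $f^i\circ\phi$ for all $i\leq m-n$.

We claim that $v$ is almost parallel to $u=(f^l\phi)'(0)$. Let $h=\lceil l/2\rceil$ and $A=Df^{l-h}(y_h)$. Since $f^h\phi(0)-y_h$ is negligible, so is $u-Au_1$, where $u_1=(f^h\phi)'(0)$ is bounded. Also $v=Av_1$ with $\abs v,\abs{v_1}\leq Mr_n$. As $\abs{\det A}=\delta^{l-h}$, we see that $\det(u,v)$ is negligible. Now $\abs u\geq M^{-C_1}$, so by orthogonal projection there is $\zeta$ with $\abs\zeta\leq M^Cr_n$ such that $v-\zeta u$ is negligible.

Put $z'=f^l\phi(\zeta)$. By Lemma \ref{lem:harnack}, $z'=z+\zeta u+O(\abs\zeta^2)$, so $z'-f^l(y')$ is negligible. By the same lemma,
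\begin{equation}\label{eq:second}
d_{n'}(z,z')\leq C\abs\zeta\leq\sqrt{r_{n'}}.
\end{equation}
From \eqref{eq:first} and \eqref{eq:second} we get $d_{n'}(z',x_{n'})\leq\e-\sqrt{r_{n'}}$. So $(*_{n'})$ applies to the pair $z'$, $f^l(y')$. Adding the three estimates, $d_{n'}(y_l,f^l(y'))\leq3\sqrt{r_{n'}}\leq\sqrt{r_n}$, as required.
\end{proof}

\subsection{The lacunary case: a family of Hénon maps}\label{ss:family}

We turn to Theorem \ref{thm:example}, with fresh notation. We will construct parameters for which $K^-\cap\overline B$ lies in the Fatou set, so that $B$ contains no saddle. We will then show that a piece of $K^-\cap B$ can be sent back to any prescribed place in $K^-\cap B$ by a small perturbation among these parameters. The theorem will follow by a Baire argument.

Fix $b$. The orbits $(x_n,x_{n-1})$ of $(x,y)\mapsto(p(x)-by,x)$ are the solutions of
\begin{equation}\label{eq:rec}
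x_{n+1}+bx_{n-1}=p(x_n).
\end{equation}
We use sup norms, and $\asymp$ means that a ratio is bounded above and below. Three constants are chosen in this order: $\e$ small, $\varsigma$ small, and $j_0$ large. Put
$$\la=100/\e,\qquad\la'=4\la/\abs b,\qquad\la_*=\sqrt{\la\la'},\qquad\vartheta=2/\la.$$
Define $\theta\in(1,2)$ by
\begin{equation}\label{eq:theta}
3(\theta-1)\log\la_*=(2-\theta)\log(1/\abs b),
\end{equation}
and let $k$ be the least integer with $\theta^{k-1}\geq60$. For small $\e$ we have $\theta^{300}\leq2$ and $k=O(\log(1/\e))$.

Choose pairwise disjoint closed disks of radius $\e$: disks $D_a$ with centers $c_a$, indexed by the letters of a finite alphabet, and disks $F_i$ with centers $\sigma_i$, for $i\in\zz/k\zz$. Each letter is either \emph{slow}, with $\la_a=\la$, or \emph{fast}, with $\la_a=\la'$. We require the centers of each of the two types to be $10\e$-dense in $\overline\dd$. There are three additional letters: a slow letter $\mathtt0$ with $c_{\mathtt0}=2$, and fast letters $\mathtt1$ and $\mathtt2$. All centers other than $c_{\mathtt0}$ have modulus at most $3/2$. The \emph{model} is the function
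$$p^0(x)=\la_a(x-c_a)\ \text{ near } D_a,\qquad p^0(x)=(x-\sigma_i)^2+e_i\ \text{ near } F_i,$$
where the constants $e_i$ will be fixed in Lemma \ref{lem:gap}. Over each $D_a$ it has a saddle fixed point $o_a$, whose unstable eigenvalue $\Lambda_a$ satisfies $\Lambda_a+b/\Lambda_a=\la_a$. Changing $\la_{\mathtt1}$ and $\la_{\mathtt2}$ by a relative amount less than $10^{-3}$, we arrange by Kronecker's theorem that $\Lambda_{\mathtt1}/\Lambda_{\mathtt0}$ and $\Lambda_{\mathtt2}/\Lambda_{\mathtt0}$ generate a dense subgroup of $\cc^*$.

By Runge's theorem, choose polynomials $p$ and $\chi_i$ which are $\varsigma$-close respectively to $p^0$ and to the indicator function of a neighborhood of $F_i$, on a fixed neighborhood of the disks and of the segment $[2,4]$. On this segment $p^0$ is extended by $\la(x-2)$. We also require $p-p^0$ and the $\chi_i$ to have double zeros at the first coordinates $z_0,z_1,z_2$ of $o_{\mathtt0},o_{\mathtt1},o_{\mathtt2}$. Finally we add to $p$ the term $(x/3)^D\prod_i(x-z_i)^2(x-\bar z_i)^2$, with $D$ very large; it is negligible near the disks and non-negative on $[2,4]$. Our family is
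$$f_t(x,y)=(p_t(x)-by,x),\qquad p_t=p+\sum t_i\chi_i,\qquad t\in\dd^k.$$

Let $\pi$ be the first projection and $\Sigma=\partial D_{\mathtt0}\cup[2+\e,\infty)$. Then
\begin{equation}\label{eq:sigma}
\pi(K_t)\cap\Sigma=\emptyset.
\end{equation}
Indeed $\abs{p_t(x)}\geq3\abs x$ for $\abs x\geq4$. So a bounded solution of \eqref{eq:rec} satisfies $\abs{x_n}\leq4$, hence $\abs{p_t(x_n)}\leq8$, whereas $\abs{p_t}>8$ on $\Sigma$.

\medskip

Let $w=a_1\cdots a_m$ be a word and $\abs u,\abs v\leq20$. The inverse of $p_t\vert_{D_a}$ is defined on $D(0,50)$ and is $(1.01/\la)$-Lipschitz. By the contraction principle, the equations \eqref{eq:rec} for $p_t$ and $1\leq n\leq m$ have a unique solution with $x_0=u$, $x_{m+1}=v$ and $x_n\in D_{a_n}$. It is holomorphic in $(u,v,t)$, and a change of the boundary values has the effect
\begin{equation}\label{eq:decay}
\abs{\Delta x_n}\leq\vartheta^n\abs{\Delta u}+\vartheta^{m+1-n}\abs{\Delta v}.
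\end{equation}
Put $X_w(u,v)=x_1$, $Y_w(u,v)=x_m$ and $A_w=\partial_vX_w$. Differentiating \eqref{eq:rec} gives a tridiagonal system, from which
\begin{equation}\label{eq:A}
A_w=\prod_{n=1}^m\ell_n\inv,\qquad\partial_uY_w=b^mA_w,\qquad\text{where }\ \ell_1=p_t'(x_1),\quad\ell_n=p_t'(x_n)-\frac b{\ell_{n-1}}.
\end{equation}
Note that $\abs{\ell_n/\la_{a_n}-1}\leq10^{-3}$.

From now on $\abs u,\abs v\leq10$ and $\norm t\leq1/2$. Uniformly in $w$, the functions $X_w$ and $Y_w$ are $O(\varsigma)$-close to those of the model, which are affine and independent of $t$. So their $t$-derivatives and their higher derivatives are $O(\varsigma)$. Since $p_t''=O(\varsigma)$ on the $D_a$, \eqref{eq:decay} and \eqref{eq:A} also give, for small $\varsigma$,
\begin{equation}\label{eq:dist}
\norm{\nabla_{u,v}\log A_w}\leq10^{-5},\qquad\norm{\nabla_t\log A_w}\leq m.
\end{equation}
In particular, for fixed $t$, $A_w$ is constant up to a relative error $10^{-3}$.

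By \eqref{eq:decay}, $X_w$ is determined up to $O(\vartheta^l)$ by $u$ and the first $l$ letters of $w$. Likewise $Y_w$ is determined up to $O(\vartheta^l)$ by $v$ and the last $l$ letters. This defines $X_\omega(u)$ for right-infinite words and $Y_\omega(v)$ for left-infinite words. The points $(v,Y_\omega(v))$ belong to $K_t^-$.

\begin{lem}\label{lem:gap}
The $e_i$ and a radius $r_0>0$ can be chosen so that the following holds for small $\varsigma$. For all $\norm t\leq r_0$ and all $i$, there are infinite words $\omega^\pm$ such that $p_t-X_{\omega^+}-bY_{\omega^-}$ has a double zero $s$ with $\abs{s-\sigma_i}\leq\e/10$.
\end{lem}

\begin{proof}
For non-empty finite words $w^\pm$, consider on $F_i$ the function
$$x\longmapsto p_t(x)-X_{w^+}(x,v)-bY_{w^-}(u,x).$$
Its derivative is $\e/10$-close to $2(x-\sigma_i)$, so it has a unique critical point, within $\e/10$ of $\sigma_i$. The critical values of two such functions differ by at most their uniform distance, as one sees by differentiating along the segment joining them. Let $e(u,v)$ be the critical value. Then $\partial_ve=-A_{w^+}$ and $\partial_ue=-b^{\abs{w^-}+1}A_{w^-}$. These derivatives are almost constant; let $\mu^+$ and $\mu^-$ be their respective moduli at the origin. We show that $w^\pm$ can be extended indefinitely while keeping
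\begin{equation}\label{eq:gap}
\abs{e(0,0)}<\mu^+/2,\qquad\abs b^2\sqrt\e/5<\mu^-/\mu^+<5\sqrt\e.
\end{equation}

By \eqref{eq:gap} there is $v\in\dd$ with $e(0,v)=0$. Append to $w^+$ a letter $a$, of either type, with $\abs{c_a-v}\leq10\e$. We have $X_{w^+a}(x,0)=X_{w^+}(x,v')$ for some $v'=v'(x)\in D_a$, so the new value of $\abs{e(0,0)}$ is at most $12\e\mu^+<\mu^-/2$. In the same way, prepend to $w^-$ a letter $a'$, of either type, so that $\abs{e(0,0)}$ becomes at most $12\e\mu^-$. The new value of $\mu^+$ is at least $\mu^+/(2\la')$, so the first condition in \eqref{eq:gap} holds again when $\e$ is small.

The ratio $\mu^-/\mu^+$ has been multiplied by $\abs{b\la_a/\la_{a'}}$, up to a relative error $10^{-2}$. We choose the types so that this factor is $4$ if $\mu^-/\mu^+\leq\sqrt\e$, and $\abs b^2/4$ otherwise. Then the second condition is preserved too. Passing to the limit gives $\omega^\pm$ and $s$.

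To start, apply the same rule on types in the model, with arbitrary letters, until the second condition holds. Then choose $e_i$ so that $e(0,0)=0$. Condition \eqref{eq:gap} persists for small $\varsigma$ and $t$.
\end{proof}

The next lemma says that the middle of a long word can be used to prescribe its multiplier.

\begin{lem}\label{lem:filler}
Let $m$ be large, let $w'$, $w''$ be words of length $\lfloor m/10\rfloor$, and let $\alpha\in\cc^*$ satisfy $\big\vert\log\abs{\alpha\la_*^m}\big\vert\leq\sqrt m$. Given $t,u,v,v'$, there is a word $w=w'\cdots w''$ of length $m$ such that the mean of $A_w(u,\cdot)$ on the segment $[v,v']$ is $\alpha(1+o(1))$. The error tends to zero as $m\to\infty$, uniformly in all the data, and $v=v'$ is allowed.
\end{lem}

\begin{proof}
Consider the words $w=w'\mathtt0^{n_0}\mathtt1^{n_1}\mathtt2^{n_2}w''$ with $n_a\geq\sqrt m/2$. Inserting one more letter $a$ in the middle of its block multiplies $A_w$ by $\Lambda_a\inv(1+o(1))$, uniformly. Indeed, by \eqref{eq:decay} both orbits are $o(1)$-close to $o_a$ near the place of insertion, and at distance $j$ from it they differ by $o(1)\vartheta^j$. The recursion in \eqref{eq:A} is a strong contraction. So the additional term $\ell_n$ is $\Lambda_a+o(1)$, and the changes in the other terms have sum $o(1)$.

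Now fix the total length $m$, take $n_2=\lceil\sqrt m\rceil$, and let $n_0,n_1\geq\sqrt m$ vary. Since $\la'\geq4\la$, the quantity $\frac1m\log\abs{A_w\la_*^m}$ exceeds $0.3$ when $n_0$ is maximal, and is less than $-0.3$ when $n_1$ is maximal. So for some intermediate choice, $\abs{A_w/\alpha}\asymp1$. Bounded changes of the $n_a$ with zero sum multiply $A_w$, up to $1+o(1)$, by arbitrary elements of the group generated by $\Lambda_{\mathtt1}/\Lambda_{\mathtt0}$ and $\Lambda_{\mathtt2}/\Lambda_{\mathtt0}$. For any given precision, finitely many of these elements suffice to approximate all the points of a compact annulus. The lemma follows.
\end{proof}

\subsection{Chains of tangencies}\label{ss:chains}

We now arrange for orbits to pass over $F_{j\bmod k}$ at time $N_j=\lfloor\theta^j\rfloor$, for all $j\geq j_0$. Put
$$m_j=N_{j+1}-N_j-1,\qquad\beta_j=b^{m_j+1},\qquad R_j=\abs b^{N_j/3},\qquad\eta_j=R_j^{1/20}.$$
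The numbers $R_j$ decrease doubly exponentially. By \eqref{eq:theta}, for small $\e$,
\begin{equation}\label{eq:R}
R_{j+1}\asymp R_j^\theta,\qquad\abs{\beta_j}=R_{j+1}^3/R_j^3,\qquad\la_*^{-m_j}\asymp R_j^2/R_{j+1},\qquad\vartheta^{m_j/10}=O(\eta_j).
\end{equation}

A \emph{chain of order $n$} consists of the following data:
\begin{itemize}
\item a parameter $t$ and points $s_j\in F_{j\bmod k}$, for $j_0\leq j\leq n$;
\item a left-infinite word $w_{j_0-1}$, words $w_j$ of length $m_j$ for $j_0\leq j<n$, and a right-infinite word $w_n$;
\item non-zero numbers $q_j$, $\rho_j$ for $j\leq n$, and monic quadratic polynomials $Q_j$ for $j<n$.
\end{itemize}
Omitting the irrelevant argument when a word is infinite, put
$$E_j(x)=p_t(x)-X_{w_j}(x,s_{j+1})-bY_{w_{j-1}}(s_{j-1},x).$$
We require that
\begin{equation}\label{eq:chain}
E_j(s_j)=q_j\rho_j^2\,Q_j(0),\qquad E_j'(s_j)=q_j\rho_j\,Q_j'(0)
\end{equation}
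for those $j\geq j_0$ such that $n-k<j\leq n$. For $j=n$ the right-hand sides are understood to be zero.

The chain of order $j_0$ is given by Lemma \ref{lem:gap} at $t=0$, with $q_{j_0}=E_{j_0}''(s_{j_0})/2$ and $\rho_{j_0}=R_{j_0}$. \emph{Step $n$}, which produces a chain of order $n+1$, has three parts.

\smallskip

(a) Apply Lemma \ref{lem:gap} to the current parameter and to $i=n+1\bmod k$. This gives $\omega^\pm$ and a double zero $s_{n+1}$. Let $q_{n+1}$ be half the second derivative at this zero; it is close to $1$.

\smallskip

(b) Choose $Q_n$. Replace $w_n$ by a word of length $m_n$ which has the same first $\lfloor m_n/10\rfloor$ letters, and ends with the last $\lfloor m_n/10\rfloor$ letters of $\omega^-$. Put $w_{n+1}=\omega^+$ and
\begin{equation}\label{eq:gamma}
\alpha_n=A_{w_n}(s_n,s_{n+1}),\qquad\rho_{n+1}=\frac{\beta_n\alpha_n^2}{q_nq_{n+1}\rho_n},\qquad\gamma_n=\frac{q_n^2q_{n+1}\rho_n^3}{\beta_n\alpha_n^3}.
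\end{equation}
These numbers are never modified afterwards. The definitions are made so that
\begin{equation}\label{eq:two}
\gamma_n=\frac{q_n\rho_n^2}{\alpha_n\rho_{n+1}}=\frac{\beta_n\alpha_n\rho_n}{q_{n+1}\rho_{n+1}^2}.
\end{equation}
Let $\Gamma_n=\gamma_{j_0}\cdots\gamma_{n-1}$. Multiplying the two expressions in \eqref{eq:two}, we see that
\begin{equation}\label{eq:rho}
q_n\rho_n^3\,\Gamma_n^2\,b^{-N_n}\ \text{ is independent of } n,\qquad\text{so}\quad\abs{\rho_n}\asymp R_n\abs{\Gamma_n}^{-2/3}.
\end{equation}
We only allow \emph{admissible} choices: the coefficients of $Q_n$ have modulus at most $n$, and $\big\vert\log\abs{\gamma_n}\big\vert\leq2n$. Hence $\abs{\rho_n}=R_ne^{O(n^2)}$.

Let $\gamma$ satisfy $\big\vert\log\abs\gamma\big\vert\leq2n-1$. By \eqref{eq:R}, a value of $\alpha_n$ giving $\gamma_n=\gamma$ has modulus $\la_*^{-m_n}e^{O(n^2)}$. So by Lemma \ref{lem:filler} we can choose $w_n$ such that $\gamma_n=\gamma(1+o(1))$ as $n\to\infty$, the relative error being always less than $10^{-2}$ if $j_0$ is large. We then say that we \emph{request} $\gamma$.

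\smallskip

(c) The equations \eqref{eq:chain} required at order $n+1$ now hold up to $O(\eta_n)$. They involve at most $k$ consecutive indices $j$, and we solve them for the corresponding unknowns $t_{j\bmod k}$ and $s_j$. When $\varsigma$ is small and $j_0$ is large, the Jacobian matrix of this system is as close as we wish to a diagonal matrix, with entries $1$ for the derivative of $E_j(s_j)$ in $t_{j\bmod k}$, and $2$ for the derivative of $E_j'(s_j)$ in $s_j$. The second derivatives are uniformly bounded. By the inverse function theorem, a correction of size $O(\eta_n)$ solves the system.

\smallskip

If $j_0$ is large, the sum of all the corrections is so small that $\norm t\leq r_0$ and $\abs{s_j-\sigma_{j\bmod k}}\leq\e/5$ throughout. So the process can be continued with any admissible choices. We call the result a \emph{chain}, and from now on $t$, $s_j$, $E_j$ denote the limiting values. These differ by $O(\eta_n)$ from the values at order $n$. The equations \eqref{eq:chain} of index $j$ are exact at order $j+k-1$, so in the limit they hold up to $O(\eta_{j+k-1})=O(R_j^3)$. Also $E_j''(s_j)=2q_j+O(\eta_{j-1})$. By Taylor's formula,
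\begin{equation}\label{eq:taylor}
E_j(s_j+\rho_jZ)=q_j\rho_j^2\Big(Q_j(Z)+O(\eta_{j-1})(1+\abs Z^2)\Big)\qquad\text{if }\abs{\rho_jZ}\leq\eta_j.
\end{equation}
All these estimates are uniform over chains.

On $\set{\abs x<10}$ define the coordinates
$$(Z,W)=\Phi_j(x,y)=\left(\frac{x-s_j}{\rho_j},\ \frac{b\,(y-Y_{w_{j-1}}(s_{j-1},x))}{q_j\rho_j^2}\right).$$
Put $T_j=\Phi_{j+1}\circ f_t^{m_j+1}\circ\Phi_j\inv$ and $H_Q(Z,W)=(Q(Z)-W,Z)$.

\begin{lem}\label{lem:rescale}
If $j_0$ is large, then for every chain, every $j\geq j_0$ and $\norm P\leq R_j^{-1/3}$,
$$\norm{T_j(P)-\gamma_jH_{Q_j}(P)}\leq R_j^{1/30}(1+\norm P^2).$$
\end{lem}

\begin{proof}
Let $P=(Z,W)=\Phi_j(x,y)$. The equation $X_{w_j}(x,x')=p_t(x)-by$ can be written
\begin{equation}\label{eq:passage}
X_{w_j}(x,x')-X_{w_j}(x,s_{j+1})=E_j(x)-q_j\rho_j^2W.
\end{equation}
If it has a solution $x'$, then $f_t^{m_j+1}(x,y)=(x',Y_{w_j}(x,x'))$. The derivative of the left-hand side in $x'$ is $\alpha_j$ up to a relative error $10^{-2}$. By \eqref{eq:two} and \eqref{eq:taylor} there is thus a solution with $\abs{x'-s_{j+1}}\leq R_j^{1/4}$. By \eqref{eq:dist}, within this distance of $(s_j,s_{j+1})$ we have $A_{w_j}=\alpha_j(1+O(m_j\eta_j))$. Writing $T_j(P)=(Z',W')$ and using \eqref{eq:A}, we get
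\begin{align*}
\alpha_j\rho_{j+1}Z'&=\big(E_j(x)-q_j\rho_j^2W\big)(1+O(m_j\eta_j)),\\
q_{j+1}\rho_{j+1}^2W'&=b\big(Y_{w_j}(x,x')-Y_{w_j}(s_j,x')\big)=\beta_j\alpha_j\rho_jZ\,(1+O(m_j\eta_j)).
\end{align*}
We conclude by \eqref{eq:two} and \eqref{eq:taylor}, since $e^{O(j)}\eta_{j-1}\leq R_j^{1/30}$ for large $j$.
\end{proof}

In particular,
\begin{equation}\label{eq:trap}
Q_j=Z^2\ \text{ and }\ \abs{\gamma_j}\leq1/3\quad\Longrightarrow\quad T_j(\dd^2)\subset\dd^2.
\end{equation}
A chain is \emph{quiet} if at all large steps we take $Q_j=Z^2$ and request $1/4$. Its \emph{domain} $\om$ is the set of points $z$ such that $f_t^{N_j}(z)\in\Phi_j\inv(\dd^2)$ for all large $j$. By \eqref{eq:trap}, it is an open subset of $K_t^+$.

\subsection{Construction of the recurrent point}\label{ss:return}

Say that two compact sets $M,M'\subset\cd$ are \emph{separable} if, given any two disjoint open balls, some polynomial automorphism sends $M$ into the first and $M'$ into the second. This holds as soon as there is a polynomial automorphism $h$ such that $\pi h(M)$ and $\pi h(M')$ lie in disjoint simply connected domains. Indeed, by Runge's theorem a shear $(x,y)\mapsto(x,y+\varphi(x))$ then moves $h(M)$ and $h(M')$ arbitrarily far apart while keeping their diameters bounded, and one finishes with a similarity. For instance, disjoint compact convex sets are separable.

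The theorem will be deduced from the following proposition, whose proof is postponed.

\begin{prop}\label{prop:return}
Consider a quiet chain, with parameter $t$ and domain $\om$. Let $M,M'\subset\om$ be separable compact sets, and let $V$ be an open set meeting $K_t^-$. Then there are quiet chains, with parameters $t_\nu\to t$ and domains $\om_\nu$, and integers $l_\nu\to\infty$, such that
$$M\subset\om_\nu\qquad\text{and}\qquad f_{t_\nu}^{l_\nu}(M')\subset V.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:example}]
The set $K_t^-$ depends continuously on $t$. It is upper semicontinuous because $G^-_t(z)$ is continuous in $(t,z)$, and lower semicontinuous because $W^u(o_{\mathtt0})$ is dense in it.

For the chain which is quiet from step $j_0$ on, the point $f_t^{-N_{j_0}}\Phi_{j_0}\inv(0)$ lies in $\om\cap K_t^-$. Fix an open ball $B$ about this point with $\overline B\subset\om$. Call a parameter \emph{good} if it comes from a quiet chain such that
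$$K_t^-\cap\overline B\subset\bigcup_{n\in\zz}f_t^n(\om).$$
Let $\mathcal Z$ be the set of limits $t$ of good parameters such that $K_t^-\cap B\neq\emptyset$. It is non-empty and locally compact. For a good parameter, $K_t^-\cap B\subset\Int K_t^+$, so $B$ contains no saddle. Since saddles persist under perturbation,
$$J_t^*\cap B=\emptyset\quad\text{for all } t\in\mathcal Z.$$

Let $U$, $V$ be balls with rational centers and radii, whose doubles $2U$, $2V$ lie in $B$. Let $\mathcal O(U,V)$ be the set of $t\in\mathcal Z$ such that either $K_t^-$ misses one of $\overline U$, $\overline V$, or $f_t^n(K_t^-\cap2U)$ meets $2V$ for some $n\geq1$. This set is open in $\mathcal Z$. To see that it is dense, let $t\in\mathcal Z$ be good, and assume that $K_t^-$ meets $\overline U$ and $\overline V$. Pick $y'\in2U\cap W^u(o_{\mathtt0})$ and $y\in2V\cap W^u(o_{\mathtt1})$.

Cover $K_t^-\cap\overline B$ by finitely many open balls $O_i$ such that $f_t^{n_i}(\overline O_i)\subset\om$ for some $n_i\in\zz$. The set $S=\bigcup f_t^{n_i}(K_t^-\cap\overline O_i)$ is compact in $\om\cap K_t^-$. Its backward iterates approach $K_t$, so by \eqref{eq:sigma}, $\pi f_t^{-n}(S)$ avoids $\Sigma$ for large $n$. Fix such an $n$, large enough that $\pi f_t^{n_i-n}(y')\in D_{\mathtt0}$ and $\pi f_t^{n_i-n}(y)\in D_{\mathtt1}$ for all $i$. Let $\hat S\subset\om$ be a compact neighborhood of $S$ such that $\pi f_t^{-n}(\hat S)$ still avoids $\Sigma$, and put
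$$M'=\{z\in\hat S:\ \pi f_t^{-n}(z)\in D_{\mathtt0}\},\qquad M=\hat S\setminus M'.$$
These sets are compact. They are separable, since the two components of $\cc\setminus\Sigma$ are simply connected. An iterate of $y'$ lies in $\Int M'$, and there is a ball $V'\subset2V$ about $y$ such that an iterate of $\overline{V'}$ lies in $\Int M$.

Apply Proposition \ref{prop:return} to $M$, $M'$ and $V'$, and let $\nu$ be large. Under $f_{t_\nu}$, every point of $K_{t_\nu}^-\cap\overline B$ has an iterate in $M\cup M'$, by upper semicontinuity. Moreover $M'$ has an iterate in $V'$, which has an iterate in $M\subset\om_\nu$. Thus $t_\nu$ is good. By lower semicontinuity $K_{t_\nu}^-$ contains points close to $y'$, and these have a forward iterate in $V'$. So $t_\nu\in\mathcal O(U,V)$, which proves the density.

By Baire's theorem, some $t$ belongs to all the $\mathcal O(U,V)$. Put $f=f_t$ and $Y=K^-\cap B$. This is a non-empty locally compact set without isolated points. The forward orbit of any non-empty open subset of $Y$ is dense in $Y$. By Baire's theorem again, there exists $z\in Y$ with $Y\subset\omega(z)$. In particular $z\in K^+$.

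Suppose that $z\in\Int K^+$, so that $(f^n)_{n\geq0}$ is equicontinuous at $z$. Choose $n_j\to\infty$ with $f^{n_j}(z)\to z$. Then $f^{n_j}\to\mathrm{id}$ uniformly on the forward orbit of $z$, hence on the invariant set $\omega(z)$. For $y\in Y\cap W^u(o_{\mathtt0})$ this gives $y=\lim f^{-n_j}(y)=o_{\mathtt0}$, which is impossible because $B$ contains no saddle. Therefore $z\in J$ and $Y\subset\omega(z)\subset J$. Since $K^-=J^-$, the theorem follows.
\end{proof}

For the proposition we need an approximation lemma; compare \cite{edo} for the same kind of degeneration argument.

\begin{lem}\label{lem:dense}
Every polynomial automorphism of $\cd$ is a locally uniform limit of compositions of homotheties $P\mapsto\gamma P$ and of maps $H_Q$, with $Q$ monic and quadratic.
\end{lem}

\begin{proof}
The automorphisms which are such limits form a closed semigroup $\mathcal G$. Conjugating by homotheties and passing to the limit, we see that $H_Q\in\mathcal G$ whenever $\deg Q\leq2$. Since $H_0$ has order $4$, $\mathcal G$ contains the shears $\mathsf S_Q(Z,W)=H_Q\circ H_0\inv(Z,W)=(Z+Q(W),W)$ of degree at most $2$, and then the whole affine group.

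Assume that $\mathcal G$ contains the shears of degree at most $n$, where $n\geq2$. Conjugating $(Z,W)\mapsto(Z,W+Z)$ by $\mathsf S_{W^n}$ gives the element
$$(Z,W)\longmapsto\big(Z+W^n-(W+Z+W^n)^n,\ W+Z+W^n\big)$$
of $\mathcal G$. Conjugate it by $(Z,W)\mapsto(s^{2n-1}Z,sW)$ and let $s\to0$. The limit is $(Z-nW^{2n-1},W)$. Products of affine conjugates of this map give all the shears of degree at most $2n-1$. So $\mathcal G$ contains all shears, and we conclude by Jung's theorem that shears and affine maps generate the automorphism group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:return}]
Let $n$ be large, with $n+1$ divisible by $4$. We construct a chain which agrees with the given one up to order $n$, so that its parameter $t'$ tends to $t$ as $n\to\infty$. The symbol $o(1)$ refers to this limit, and is uniform in the admissible choices made at later steps. Put $P_j=\Phi_j\circ f_t^{N_j}$ for the given chain, and let $P_j'$ be the corresponding maps for the new one.

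\medskip

\noindent\emph{Stage 1: recovering the shape of $M\cup M'$.} Fix a compact subset of $\om$, and an index $j_1$ such that $P_{j_1}$ sends it into $\dd^2$ and the given chain is quiet from step $j_1$ on. On this set, Lemma \ref{lem:rescale} gives
$$\norm{P_{j+1}}\leq0.26\,(\norm{P_j}+\norm{P_j}^2)+2R_j^{1/30}\qquad(j\geq j_1),$$
whence $\norm{P_j}=O(3^{-j})$ and $P_{j+1}=\gamma_jH_0P_j+O(9^{-j})$. Therefore the maps $\Psi_j=\Gamma_j\inv H_0^{-j}P_j$ satisfy
\begin{equation}\label{eq:psi}
\Psi_{j+1}-\Psi_j=O((5/9)^j),
\end{equation}
and they converge locally uniformly on $\om$ to a map $\Psi$. By \eqref{eq:rho} their Jacobian is a non-zero constant independent of $j$, so $\Psi$ is a local biholomorphism.

Each $\Phi_j$ is a locally uniform limit of polynomial automorphisms. So near $M\cup M'$, $\Psi$ is a uniform limit of polynomial automorphisms $h_i$. By the inverse function theorem, $h_i\inv\circ\Psi\to\mathrm{id}$ uniformly on $M\cup M'$. It follows that $\Psi(M)$ and $\Psi(M')$ are separable.

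For each fixed large $j$ we have $P_j'=P_j+o(1)$ on $M\cup M'$. Moreover \eqref{eq:psi} holds for the new chain when $j_1\leq j<n$, with a constant independent of $n$. Thus $\Gamma_n\inv H_0^{-n}P_n'=\Psi+o(1)$. At step $n$ we take $Q_n=Z^2$ and request $\Gamma_n\inv$, which is admissible. We obtain
$$P_{n+1}'=\Psi+o(1)\quad\text{on } M\cup M'.$$

\medskip

\noindent\emph{Stage 2: shrinking the two sets.} Any fixed composition $g$ as in Lemma \ref{lem:dense} can be \emph{executed} in a bounded number of steps. To do so, we use one step for each factor $\gamma H_Q$, and we incorporate the initial homothety, if any, in the request of the preceding step. For large $n$ these choices are admissible, and by Lemma \ref{lem:rescale} their effect on bounded sets is $g+o(1)$.

Let $g_*=\gamma H_Q$ with $Q=Z^2-\gamma^{-2}$. This map is conjugate to $(Z^2-1-\gamma^2W,Z)$. We fix $\gamma$ so small that it has a cycle of period $2$ with multipliers of modulus less than $1/10$. There are then disjoint balls $B_1$, $B_2$ about the points of the cycle, relative to adapted norms, such that every holomorphic map close to $g_*$ sends each of them into the other and is $1/2$-Lipschitz there.

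By separability and Lemma \ref{lem:dense}, we can execute a composition sending $\Psi(M)$ into $B_1$ and $\Psi(M')$ into $B_2$. Next we execute $g_*$ exactly $n+1$ times. Finally we execute a composition sending $\overline B_1$ into $\dd^2$ and $\overline B_2$ into $(1000,0)+\dd^2$. This brings us to an index $n_1=2n+O(1)$ with $P_{n_1}'(M)\subset\dd^2$.

At all the steps $j\geq n_1$ we will have $Q_j=Z^2$ and $\abs{\gamma_j}\leq1/3$, and the chain will be quiet. By \eqref{eq:trap}, its domain will contain $M$. So it only remains to guide $M'$.

For this we use a reference orbit $\hat P_j=(\hat Z_j,\hat W_j)$. It starts at the center of $B_2$ just before the first execution of $g_*$, and obeys $\hat P_{j+1}=\gamma_jH_{Q_j}(\hat P_j)$. Unlike $P_j'$, it is known before step $j$ is performed, so our choices may depend on it. Put
$$\Delta_j=\sup_{M'}\Vert P_j'-\hat P_j\Vert\big/\vert\hat Z_j\vert\qquad(j\geq n_1).$$
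By the contraction and Lemma \ref{lem:rescale}, $\Delta_{n_1}=O(2^{-n})$.

\medskip

\noindent\emph{Stage 3: moving $M'$ away from $M$.} Let
$$\Theta_j=\log(1/R_{j+1})+\tfrac23\log\abs{\Gamma_{n_1}}+j/3.$$
Since $\log\abs{\Gamma_{n_1}}=O(n)$, for $j\geq n_1$ we have $\Theta_j\sim\log(1/R_{j+1})\asymp\theta^j$. Let $n_2$ be the least integer $j>n_1$ such that $\Theta_j\leq2^{j-n_1}$. As $\theta^{300}\leq2$, we have $n_2-n_1\leq n_2/250\leq n/100$. For $n_1<j\leq n_2$ put
$$u_j=5+2^{j-n_2-1}\Theta_{n_2},\qquad\text{so that}\quad5\leq u_{n_1+1}\leq6\quad\text{and}\quad u_{j+1}=2u_j-5.$$
For $n_1\leq j<n_2$ we request $e^{u_{j+1}}/(\hat Z_j^2-\hat W_j)$. By induction,
$$\hat Z_{j+1}=e^{u_{j+1}}(1+o(1)),\qquad\vert\hat W_{j+1}\vert\leq\vert\hat Z_{j+1}\vert,\qquad-10\leq\log\abs{\gamma_j}\leq-4.$$
For $j<n_2$ we have $(\theta/2)^{n_2+1-j}\leq\theta^2/4<0.3$, hence $\Vert\hat P_j\Vert\leq R_j^{-0.3}$. So Lemma \ref{lem:rescale} applies as long as $\Delta_j\leq1/2$, and it gives $\Delta_{j+1}\leq3\Delta_j+O(R_j^{1/30})$. Consequently
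\begin{equation}\label{eq:end}
\Delta_{n_2}=O(3^{n/100}2^{-n})=o(1),\qquad\big\vert\log\abs{\Gamma_{n_2}/\Gamma_{n_1}}\big\vert\leq n_2/25.
\end{equation}

\medskip

\noindent\emph{Stage 4: aiming at $V$.} For any left-infinite word $\omega$, the graph of $Y_\omega$ over $D_{\mathtt0}$ crosses transversally the curve $\set{x=X_{\mathtt{000}\cdots}(y)}$, which lies in $W^s(o_{\mathtt0})$. Since $W^u(o_{\mathtt0})$ meets $V$, the inclination lemma provides $v_\omega\in D_{\mathtt0}$ such that $(v_\omega,Y_\omega(v_\omega))$ has a forward iterate in $V$. The space of words is compact. So we can choose these points, integers $i_\omega\geq0$, and $r>0$ independent of $\omega$, such that
\begin{equation}\label{eq:target}
f_{t'}^{i_\omega}\Big(B\big((v_\omega,Y_\omega(v_\omega)),r\big)\Big)\subset V\qquad\text{whenever }\norm{t'-t}\leq r.
\end{equation}

Now let $j=n_2$. Part (a) of step $j$ supplies $\omega=\omega^-$ and $s_{j+1}$. Put $v=v_\omega$, note that $\abs{v-s_{j+1}}\asymp1$, and set
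$$\alpha=\frac{q_j\rho_j^2\hat Z_j^2}{v-s_{j+1}}.$$
By \eqref{eq:rho},
$$\log\abs\alpha=2\log R_j-\tfrac43\log\abs{\Gamma_j}+\Theta_j+O(1)=\log(R_j^2/R_{j+1})+O(n).$$
By \eqref{eq:R} and Lemma \ref{lem:filler}, we can choose $w_j$ so that the mean of $A_{w_j}(s_j,\cdot)$ on $[s_{j+1},v]$ is $\alpha(1+o(1))$. Then $\abs{\alpha_j}\asymp\abs\alpha$. Substituting in \eqref{eq:gamma} and using \eqref{eq:end}, we get
$$\log\abs{\gamma_j}=2\log\abs{\Gamma_j/\Gamma_{n_1}}-j+O(1)\in[-1.1j,-0.9j].$$
So this choice is admissible and $\abs{\gamma_j}\leq1/3$. At all later steps we request $1/4$.

Let $(x,y)\in f_{t'}^{N_j}(M')$. Then $\abs{x-s_j}\asymp\abs\alpha^{1/2}=o(\eta_j)$. By \eqref{eq:taylor} and \eqref{eq:end}, and since $\hat Z_j\to\infty$, the right-hand side of \eqref{eq:passage} equals $\alpha(v-s_{j+1})(1+o(1))$. By \eqref{eq:dist} and the choice of $w_j$, so does the left-hand side at $x'=v$. The derivative of the latter in $x'$ is $\alpha$ up to a relative error $10^{-2}$. Hence \eqref{eq:passage} has a solution $x'=v+o(1)$, and
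$$f_{t'}^{m_j+1}(x,y)=(x',Y_{w_j}(x,x'))=(v,Y_\omega(v))+o(1).$$
By \eqref{eq:target}, $f_{t'}^{N_{j+1}+i_\omega}(M')\subset V$ for large $n$. This proves the proposition, and with it Theorem \ref{thm:example}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bls} E. Bedford, M. Lyubich, J. Smillie. \emph{Polynomial diffeomorphisms of $\cd$. IV: The measure of maximal entropy and laminar currents.} Invent. Math. 112 (1993).

\bibitem{bs1} E. Bedford, J. Smillie. \emph{Polynomial diffeomorphisms of $\cd$: currents, equilibrium measure and hyperbolicity.} Invent. Math. 103 (1991).

\bibitem{bs2} E. Bedford, J. Smillie. \emph{Polynomial diffeomorphisms of $\cd$. II: Stable manifolds and recurrence.} J. Amer. Math. Soc. 4 (1991).

\bibitem{bb} P. Berger, S. Biebler. \emph{Emergence of wandering stable components.} J. Amer. Math. Soc. 36 (2023); arXiv:2001.08649.

\bibitem{biebler} S. Biebler. \emph{A complex gap lemma.} arXiv:1810.02544.

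\bibitem{buzzard} G. Buzzard. \emph{Infinitely many periodic attractors for holomorphic maps of 2 variables.} Ann. of Math. 145 (1997).

\bibitem{cv} E. Colli, E. Vargas. \emph{Non-trivial wandering domains and homoclinic bifurcations.} Ergodic Theory Dynam. Systems 21 (2001).

\bibitem{cp} S. Crovisier, E. Pujals. \emph{Strongly dissipative surface diffeomorphisms.} Comment. Math. Helv. 93 (2018).

\bibitem{closing} R. Dujardin. \emph{A closing lemma for polynomial automorphisms of $\cd$.} arXiv:1709.01378.

\bibitem{saddle} R. Dujardin. \emph{Saddle hyperbolicity implies hyperbolicity for polynomial automorphisms of $\cd$.} arXiv:1806.10917.

\bibitem{dl} R. Dujardin, M. Lyubich. \emph{Stability and bifurcations for dissipative polynomial automorphisms of $\cd$.} Invent. Math. 200 (2015).

\bibitem{edo} E. Edo. \emph{Closed subgroups of the polynomial automorphism group containing the affine subgroup.} Transform. Groups 23 (2018).

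\bibitem{fm} S. Friedland, J. Milnor. \emph{Dynamical properties of plane polynomial automorphisms.} Ergodic Theory Dynam. Systems 9 (1989).

\bibitem{gp} L. Guerini, H. Peters. \emph{Julia sets of complex Hénon maps.} arXiv:1706.00220.

\bibitem{katok} A. Katok. \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms.} Publ. Math. IHÉS 51 (1980).

\bibitem{ks} S. Kiriki, T. Soma. \emph{Takens' last problem and existence of non-trivial wandering domains.} Adv. Math. 306 (2017).

\bibitem{lp} M. Lyubich, H. Peters. \emph{Structure of partially hyperbolic Hénon maps.} arXiv:1712.05823.

\bibitem{turaev} D. Turaev. \emph{Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps.} Nonlinearity 16 (2003).

\end{thebibliography}

\end{document}
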